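\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsfonts,amssymb}
\usepackage[scale=.7]{geometry}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\fin}{f^{\mathrm{in}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}

\title[Vlasov-Poisson below the Horst-Hunze exponent]{On weak solutions of the Vlasov-Poisson system below the Horst-Hunze exponent}
\author{Claude}
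\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the three-dimensional Vlasov-Poisson system with unbounded initial data. Horst and Hunze proved in 1984 that global distributional solutions exist for finite energy data in $L^1\cap L^p$ when $p\geq(12+3\sqrt5)/11\simeq1.70$. We lower this exponent to $3/2$, for both signs of the force. One velocity moment suffices, and the force kernel may be any function bounded by $|x|^{-2}$. The main tool is a space-time bound on the density, obtained by applying compensated integrability to each dyadic level set of the distribution function. The same bound shows that every finite energy Lagrangian solution with such data is a distributional solution. We then prove that $3/2$ is optimal in the gravitational case. There is a finite energy datum, lying in $L^p$ for all $p<3/2$, for which no distributional solution satisfies the energy and Casimir inequalities, even for a short time.

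\medskip

\noindent\textsc{Keywords: } Vlasov-Poisson; Weak solutions; Lagrangian solutions; Compensated integrability; Critical exponent; Steady states.

\medskip
\noindent\textsc{Mathematics Subject Classification (2020): 35Q83; 35D30; 35B45; 35Q85.}
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The Vlasov-Poisson system is the basic kinetic model for a collisionless plasma and for a large system of stars. Each particle moves in the field created by the whole population, and the distribution function $f\equiv f(t,x,v)\geq0$ is constant along the trajectories. Here $t\geq0$ is the time, $x\in\RR^3$ the position and $v\in\RR^3$ the velocity. The equation has no smoothing effect on $f$, so a singularity present in the initial datum stays forever.

We write the system as
\begin{equation}\label{eq:VP}
\left\{
\begin{array}{l}
\partial_tf+v\cdot\nabla_xf+E\cdot\nabla_vf=0,\\[.6em]
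\displaystyle E=K\ast\rho,\qquad \rho(t,x)=\int_{\RR^3}f(t,x,v)\dd v,\\[.9em]
f(0,x,v)=\fin(x,v).
\end{array}
\right.
\end{equation}
The kernel $K:\RR^3\to\RR^3$ is a Borel function such that
\begin{equation}\label{eq:K}
|K(x)|\leq|x|^{-2}.
\end{equation}
By the \emph{Poisson case} we mean $K(x)=\gamma x/|x|^3$, with $\gamma=1$ for a plasma and $\gamma=-1$ for gravitation. In that case the energy is $\cE(f)=\cT(f)+\frac\gamma2\cD(\rho,\rho)$, where
\[
\cT(f)=\frac12\iint_{\RR^6}|v|^2f\dd x\dd v,\qquad
\cD(\rho,\tilde\rho)=\iint_{\RR^6}\frac{\rho(x)\tilde\rho(y)}{|x-y|}\dd x\dd y.
\]

A \emph{weak solution} on $[0,T)$ is a non-negative function $f\in L^\infty(0,T;L^1(\RR^6))$ such that $Ef\in L^1_\loc([0,T)\times\RR^6)$ and
\begin{equation}\label{eq:weak}
\int_0^T\!\!\iint_{\RR^6}f\,(\partial_t\varphi+v\cdot\nabla_x\varphi+E\cdot\nabla_v\varphi)\dd x\dd v\dd t+\iint_{\RR^6}\fin\varphi(0)\dd x\dd v=0
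\end{equation}
for all $\varphi\in\mathcal C_c^\infty([0,T)\times\RR^6)$. Our question is how much integrability $\fin$ must have for such a solution to exist. The obstacle is the product $Ef$. If $f\in L^p$ has finite kinetic energy, then $\rho\in L^r$ with $r=\frac{5p-3}{3p-1}$, and $E\in L^q$ with $\frac1q=\frac1r-\frac13$. H\"older's inequality applies to $Ef$ when $\frac1p+\frac1q\leq1$, that is when
\begin{equation}\label{eq:HH}
p\geq\frac{12+3\sqrt5}{11}\simeq1.70.
\end{equation}

Global weak solutions were first built for bounded data of finite energy by Arsen'ev \cite{Ars} and by Illner and Neunzert \cite{IN}. Horst and Hunze \cite{HH} extended the construction to the whole range \eqref{eq:HH}. To our knowledge this exponent has not been lowered since. The theory for bounded data has gone much further. It includes global classical solutions \cite{Pfa}, propagation of velocity moments \cite{LP,Pal} and solutions of infinite energy \cite{Per}. A survey can be found in \cite{Rein}.

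Below \eqref{eq:HH}, existence has been obtained by changing the notion of solution. DiPerna and Lions \cite{DL88} introduced renormalized solutions, for which the equation is only imposed on bounded functions of $f$. Bohun, Bouchut and Crippa \cite{BBC} and Ambrosio, Colombo and Figalli \cite{ACF} developed a theory of Lagrangian solutions, that is solutions transported by a flow, for merely integrable data. These works do not need $Ef$ to be locally integrable, and they leave open whether \eqref{eq:weak} holds when \eqref{eq:HH} fails.

The computation leading to \eqref{eq:HH} is made at a fixed time and ignores dispersion. For free transport, the density is more integrable after integration in time, by the Strichartz estimates of Castella and Perthame \cite{CP}. In our setting the field is too rough to be treated as a perturbation of free transport. We use instead the compensated integrability of Serre \cite{Serre18,Serre19}, which only needs the balance of mass and momentum. Serre applied it to the moments of kinetic equations, and in \cite{Serre19} to the Vlasov-Poisson system, where a repulsive force can be written as the divergence of a non-negative tensor. Here the force is kept as a source term, whatever its sign, and the inequality is applied separately to each dyadic level set of $f$.

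The exponent at which we arrive is suggested by scaling. In the Poisson case, the map
\[
f\mapsto\eps^{-2}f(t/\eps,x/\eps,v)
\]
sends solutions to solutions. It multiplies the mass and the energy by $\eps$, and it preserves both $\|f\|_{L^{3/2}}$ and $\iint|E|f\dd x\dd v$. A very small gravitationally bound cluster thus carries a total force of order one at all times, while its $L^p$ norm is small for every $p<3/2$.

\subsection*{Main results}

Throughout the paper $\fin$ is non-negative, and we set
\begin{equation}\label{eq:MPN}
\cM=\iint_{\RR^6}\fin\dd x\dd v,\qquad \cP=\iint_{\RR^6}|v|\fin\dd x\dd v,\qquad \cN=\|\fin\|_{L^{3/2}(\RR^6)}.
\end{equation}
By the \emph{Casimir inequalities} and the \emph{energy inequality} at time $t$ we mean respectively
\begin{gather}
\iint_{\RR^6}(f(t)-s)_+\dd x\dd v\leq\iint_{\RR^6}(\fin-s)_+\dd x\dd v\quad\text{for all }s\geq0,\label{eq:casimir}\\
\cT(f(t))+\cD(\rho(t),\rho(t))<\infty\quad\text{and}\quad\cE(f(t))\leq\cE(\fin).\label{eq:energy}
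\end{gather}
Our first theorem gives weak solutions down to the exponent $3/2$, endpoint included.

\begin{theo}[Global weak solutions]\label{theo:exist}
Assume \eqref{eq:K} and let $\cM$, $\cP$ and $\cN$ be finite. Then \eqref{eq:VP} has a weak solution on $[0,\infty)$. It is weakly continuous in time with values in $L^1(\RR^6)$, conserves the mass and satisfies \eqref{eq:casimir} for all $t\geq0$. There is a universal constant $C$ such that for all $T>0$
\begin{align}
\sup_{0\leq t\leq T}\iint_{\RR^6}|v|f\dd x\dd v+\int_0^T\!\!\iint_{\RR^6}|E|f\dd x\dd v\dd t&\leq C\,(\cP+\cN^4T),\label{eq:force}\\
\int_0^T\left(\|\rho(t)\|_{L^{3/2}}^3+\|E(t)\|_{L^3}^3\right)\dd t&\leq C\,\cN^2(\cP+\cN^4T).\label{eq:density}
\end{align}
In the Poisson case the solution is Lagrangian in the sense of Definition~\ref{def:lag}, and if $\cT(\fin)<\infty$ it satisfies \eqref{eq:energy} for all $t\geq0$.
\end{theo}

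The proof is completed in Section~\ref{sec:proof1}. Its core is Proposition~\ref{prop:key}, which bounds $\rho$ in $L^3_tL^{3/2}_x$ in terms of $\cN$, $\cP$ and the total variation of the velocities of the particles. This total variation is the integral of $|E|f$, which is in turn controlled by $\rho$, and the resulting inequality is sublinear. The energy plays no part in this argument, which is why $K$ needs neither a sign nor a symmetry. The linear growth in $T$ cannot be improved, as any non-trivial gravitational steady state shows.

The estimates do not depend on the way the solution is constructed.

\begin{theo}[Lagrangian solutions]\label{theo:lag}
Assume \eqref{eq:K} and let $\cM$, $\cP$ and $\cN$ be finite. Let $f$ be any Lagrangian solution of \eqref{eq:VP} on $[0,T]$ such that $E\in L^2((0,T)\times\RR^3)$. Then $f$ satisfies \eqref{eq:force} and \eqref{eq:density}, and it is a weak solution on $[0,T)$.
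\end{theo}

In the Poisson case the assumption on $E$ says that the potential energy is integrable in time. Renormalized solutions whose kinetic and potential energies are integrable in time are Lagrangian by \cite{ACF}, so the theorem applies to them. The additional difficulty, dealt with in Section~\ref{sec:lag}, is that the quantity to be estimated is not known to be finite beforehand.

Our last theorem shows that both results fail below $3/2$.

\begin{theo}[Non-existence]\label{theo:sharp}
Consider the Poisson case with $\gamma=-1$. There is a datum $\fin$ with finite kinetic and potential energies, which belongs to $L^p(\RR^6)$ for all $1\leq p<3/2$ and to the weak space $L^{3/2,\infty}(\RR^6)$, such that the following holds.
\begin{itemize}
\item[(i)] For no $T>0$ is there a weak solution on $[0,T)$ that satisfies \eqref{eq:casimir} and \eqref{eq:energy} for almost every $t\in(0,T)$.
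\item[(ii)] The function $f(t)=\fin$ is a Lagrangian solution, its field lies in $L^2(\RR^3)$, and it is not a weak solution.
\end{itemize}
\end{theo}

The datum is a minimizer of the energy in a ball of $L^1\cap L^{3/2,\infty}$. Under \eqref{eq:casimir} and \eqref{eq:energy} a solution has to remain a minimizer, and we show that every minimizer has a central cusp at which $Ef$ is not integrable. The proof ends in Section~\ref{sec:proof3}.

Theorems~\ref{theo:exist} and~\ref{theo:sharp} settle the question for gravitation. Weak solutions satisfying \eqref{eq:casimir} and \eqref{eq:energy} exist for every datum in $L^1\cap L^p$ with finite kinetic and potential energies \emph{if and only if} $p\geq3/2$. For a plasma we obtain the same sufficient condition, and we do not know whether it is necessary. Nothing is claimed about uniqueness.

\subsection*{Outline}

Section~\ref{sec:dens} contains the space-time estimates on the density, which hold for any incompressible family of trajectories. They are applied to the Cauchy problem in Section~\ref{sec:cauchy}, where Theorems~\ref{theo:exist} and~\ref{theo:lag} are proved. Section~\ref{sec:steady} deals with the singular steady states and Theorem~\ref{theo:sharp}.

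\section{Space-time estimates on the density}\label{sec:dens}

In this section the force is arbitrary, and only the incompressibility of the motion in phase space is used. We write $z=(x,v)$, $|A|$ for the Lebesgue measure of a set $A$, and $Z_\#g$ for the image of the measure $g\dd z$ under a map $Z$. The letters $C$ and $c$ stand for positive constants that may change from line to line. They are universal unless we say otherwise.

\subsection{Incompressible families of trajectories}

Fix $T>0$ and a non-negative Borel function $\fin\in L^1(\RR^6)$, and let $\cO=\{\fin>0\}$.

\begin{defi}\label{def:lag}
An incompressible family is a Borel map $Z=(X,V):[0,T]\times\cO\to\RR^6$ with the following two properties.
\begin{itemize}
\item[(a)] For almost every $z\in\cO$ the curve $t\mapsto Z(t,z)$ is absolutely continuous, $Z(0,z)=z$ and $\dot X=V$.
\item[(b)] For all $t\in[0,T]$ and all Borel sets $A\subset\RR^6$, $|\{z\in\cO:Z(t,z)\in A\}|\leq|A|$.
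\end{itemize}
A function $f$ is a Lagrangian solution of \eqref{eq:VP} on $[0,T]$ if $f(t)=Z(t)_\#\fin$ for an incompressible family such that $\dot V=E(t,X)$ almost everywhere, with $E=K\ast\rho$. It is a Lagrangian solution on $[0,\infty)$ if this holds for every $T$.
\end{defi}

Given an incompressible family, we put
\[
\ell(z)=|v|+\int_0^T|\dot V(t,z)|\dd t.
\]
This is finite almost everywhere on $\cO$, and $|V(t,z)|\leq\ell(z)$. For a Borel set $\Omega\subset\cO$ we define
\[
f_\Omega(t)=Z(t)_\#(\fin\one_\Omega),\quad \rho_\Omega=\int_{\RR^3}f_\Omega\dd v,\quad
m(\Omega)=\int_\Omega\fin\dd z,\quad \Pi(\Omega)=\int_\Omega\ell\,\fin\dd z\in[0,\infty].
\]
All four are countably additive in $\Omega$. By (b), $f_\Omega(t)$ is a function, and it is bounded by $\lambda$ whenever $\fin\leq\lambda$ on $\Omega$.

\subsection{Bounded distribution functions}

We use the following form of compensated integrability.

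\begin{prop}[Serre \cite{Serre18,Serre19}]\label{prop:serre}
Let $A$ be a bounded, compactly supported, measurable function on $\RR^4$ with values in the symmetric non-negative $4\times4$ matrices. If its row-wise divergence $\operatorname{Div}A$ is a finite measure, of total mass $\|\operatorname{Div}A\|$, then
\[
\int_{\RR^4}(\det A)^{1/3}\dd y\leq C\,\|\operatorname{Div}A\|^{4/3}.
\]
\end{prop}

In the next lemma, the choice of the tensor and the optimization of the unit of time follow \cite{Serre18}.

\begin{lem}[$L^2$ bound]\label{lem:L2}
If $\fin\leq\lambda$ on $\Omega$, then
\begin{equation}\label{eq:L2}
\int_0^T\!\!\int_{\RR^3}\rho_\Omega^2\dd x\dd t\leq C\,\lambda^{2/3}\,m(\Omega)^{1/3}\,\Pi(\Omega).
\end{equation}
\end{lem}

\begin{proof}
By monotone convergence we may assume that $|x|+\ell(z)$ is bounded on $\Omega$. Then $f_\Omega$ is bounded and compactly supported. We may also assume that $m=m(\Omega)>0$, in which case $0<\Pi=\Pi(\Omega)<\infty$. Let $w=\Pi/m$, and define a tensor on $\RR^4$ by
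\[
A(wt,x)=\int_{\RR^3}\binom wv\otimes\binom wv\,f_\Omega(t,x,v)\dd v\quad\text{for }0<t<T,
\]
and by $A=0$ elsewhere.

We first bound the divergence of $A$. For $\varphi\in\mathcal C_c^1(\RR^4)$, the relation $\dot X=V$ gives
\[
\int_{\RR^4}A\nabla\varphi\dd y=w\int_\Omega\int_0^T\binom w{V(t,z)}\frac{\mathrm d}{\mathrm dt}\big[\varphi(wt,X(t,z))\big]\dd t\;\fin(z)\dd z.
\]
After an integration by parts in $t$, the norm of the inner integral is at most
\[
\Big(2w+|v|+|V(T,z)|+\int_0^T|\dot V(t,z)|\dd t\Big)\|\varphi\|_{L^\infty}\leq2\,(w+\ell(z))\,\|\varphi\|_{L^\infty}.
\]
Therefore $\|\operatorname{Div}A\|\leq Cw(wm+\Pi)\leq Cw\Pi$.

Next we bound the determinant from below. Fix $(t,x)$ with $\rho_\Omega(t,x)>0$, and let $u$ and $\Sigma$ be the mean and the covariance matrix of the probability density $f_\Omega(t,x,\cdot)/\rho_\Omega(t,x)$. The matrix $\Sigma$ is positive definite, and
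\[
A(wt,x)=\rho_\Omega\begin{pmatrix}w^2&wu^\top\\ wu&u\otimes u+\Sigma\end{pmatrix},\qquad\det A(wt,x)=w^2\rho_\Omega^4\det\Sigma.
\]
The function $(v-u)^\top\Sigma^{-1}(v-u)$ has mean $3$. By Markov's inequality, the ellipsoid where it is at most $6$ has probability at least $1/2$. The volume of this ellipsoid is $C(\det\Sigma)^{1/2}$, and $f_\Omega\leq\lambda$. Hence $\rho_\Omega\leq C\lambda(\det\Sigma)^{1/2}$, so that
\[
(\det A(wt,x))^{1/3}\geq c\,w^{2/3}\lambda^{-2/3}\rho_\Omega(t,x)^2.
\]
Since $\mathrm dy=w\dd t\dd x$, Proposition~\ref{prop:serre} gives
\[
w^{5/3}\lambda^{-2/3}\int_0^T\!\!\int_{\RR^3}\rho_\Omega^2\dd x\dd t\leq C(w\Pi)^{4/3}.
\]
As $w^{-1/3}\Pi^{4/3}=m^{1/3}\Pi$, this is \eqref{eq:L2}.
\end{proof}

\subsection{Distribution functions in $L^{3/2}$}

Assume now that $\cN<\infty$, and split $\cO$ into the level sets
\[
\Omega_j=\{2^{j-1}<\fin\leq2^j\},\qquad j\in\ZZ.
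\]
Their masses satisfy
\begin{equation}\label{eq:masses}
\sum_{j\in\ZZ}2^{j/2}m(\Omega_j)\leq\sqrt2\,\cN^{3/2}.
\end{equation}
On the high level sets the factor $m(\Omega)^{1/3}$ in \eqref{eq:L2} is thus small. This gain is what leads to the exponent $3/2$.

\begin{prop}[Density estimates]\label{prop:key}
For every incompressible family and every Borel set $\Omega\subset\cO$,
\begin{equation}\label{eq:key}
\int_0^T\|\rho_\Omega(t)\|_{L^{3/2}}^3\dd t\leq C\,\cN^2\,\Pi(\Omega).
\end{equation}
If moreover $\fin\leq2^J$ on $\Omega$ for some $J\in\ZZ$, then
\begin{equation}\label{eq:keyL2}
\|\rho_\Omega\|_{L^2((0,T)\times\RR^3)}\leq C\,2^{J/4}\,\cN^{1/4}\,\Pi(\Omega)^{1/2}.
\end{equation}
\end{prop}

\begin{proof}
We may assume that $\Pi(\Omega)<\infty$. Let $\rho_j=\rho_{\Omega\cap\Omega_j}$. By \eqref{eq:masses}, $m(\Omega_j)^{1/3}\leq C2^{-j/6}\cN^{1/2}$, so Lemma~\ref{lem:L2} gives
\begin{equation}\label{eq:level}
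\int_0^T\!\!\int_{\RR^3}\rho_j^2\dd x\dd t\leq C\,2^{j/2}\,\cN^{1/2}\,\Pi(\Omega\cap\Omega_j).
\end{equation}
Taking square roots and summing over $j\leq J$ proves \eqref{eq:keyL2}.

To prove \eqref{eq:key} we argue as in real interpolation. Consider
\[
\alpha=\sum_{j\in\ZZ}2^{j/2}\rho_j,\qquad\beta=\sum_{j\in\ZZ}2^{-j/2}\rho_j^2.
\]
By \eqref{eq:masses} and \eqref{eq:level},
\[
\|\alpha(t)\|_{L^1}\leq\sqrt2\,\cN^{3/2}\quad\text{for all }t,\qquad\int_0^T\|\beta(t)\|_{L^1}\dd t\leq C\cN^{1/2}\Pi(\Omega).
\]
At almost every point we have
\[
\rho_\Omega=\sum_{j\in\ZZ}\rho_j\leq\sum_{j\in\ZZ}\min\big(2^{-j/2}\alpha,\,2^{j/4}\beta^{1/2}\big)\leq C(\alpha\beta)^{1/3},
\]
as one sees by splitting the sum where $2^{3j/4}$ crosses $\alpha\beta^{-1/2}$. The Cauchy-Schwarz inequality then yields
\[
\|\rho_\Omega(t)\|_{L^{3/2}}^3\leq C\Big(\int_{\RR^3}\sqrt{\alpha\beta}\dd x\Big)^2\leq C\|\alpha(t)\|_{L^1}\|\beta(t)\|_{L^1},
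\]
and it remains to integrate in time.
\end{proof}

\section{The Cauchy problem}\label{sec:cauchy}

We now couple the trajectories to the field. In the whole section \eqref{eq:K} holds and $\cM$, $\cP$, $\cN$ are finite. We shall need four instances of the Hardy-Littlewood-Sobolev inequality \cite[Theorem 4.3]{LL}, namely
\begin{gather}
\big\||x|^{-2}\ast g\big\|_{L^3}\leq C\|g\|_{L^{3/2}},\qquad\big\||x|^{-2}\ast g\big\|_{L^2}\leq C\|g\|_{L^{6/5}},\label{eq:HLS}\\
\big\||x|^{-1}\ast g\big\|_{L^6}\leq C\|g\|_{L^{6/5}},\qquad|\cD(g,\tilde g)|\leq C\|g\|_{L^{6/5}}\|\tilde g\|_{L^{6/5}}.\label{eq:HLS2}
\end{gather}

\subsection{The regularized system}

Let $\eta\in\mathcal C_c^\infty(\RR^3)$ be radial and non-negative with integral one. Set $\eta_n(x)=n^3\eta(nx)$ and $K_n=K\ast\eta_n$. Since $K\in L^1+L^\infty$, the kernel $K_n$ is smooth and bounded, with bounded derivatives. For such a kernel the system \eqref{eq:VP} has a global solution $f_n$ with datum $\fin$, by the classical fixed point argument on the characteristics \cite{Dob}. It is given by $f_n(t)=\fin\circ Z_n(t)^{-1}$, where $Z_n$ is the volume preserving flow of $(v,E_n)$ and
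\[
E_n=K_n\ast\rho_n=K\ast(\eta_n\ast\rho_n).
\]
In particular, all the functions $f_n(t)$ are equimeasurable with $\fin$.

\begin{prop}[Uniform estimates]\label{prop:unif}
Let $T>0$ and $\Pi_n=\cP+\int_0^T\!\int_{\RR^3}|E_n|\rho_n\dd x\dd t$. Then
\begin{equation}\label{eq:unif}
\Pi_n\leq C(\cP+\cN^4T),\qquad\int_0^T\left(\|\rho_n\|_{L^{3/2}}^3+\|E_n\|_{L^3}^3\right)\dd t\leq C\cN^2(\cP+\cN^4T).
\end{equation}
\end{prop}

\begin{proof}
The flow $Z_n$ is an incompressible family with $\Pi(\cO)=\Pi_n$, and $\Pi_n$ is finite because $E_n$ is bounded. By \eqref{eq:K} and \eqref{eq:HLS}, $\|E_n\|_{L^3}\leq C\|\rho_n\|_{L^{3/2}}$. H\"older's inequality and \eqref{eq:key} thus give
\[
\Pi_n\leq\cP+C\int_0^T\|\rho_n\|_{L^{3/2}}^2\dd t\leq\cP+C\,T^{1/3}(\cN^2\Pi_n)^{2/3}\leq\cP+\frac23\Pi_n+C\cN^4T.
\]
This is the first bound. The second one follows from \eqref{eq:key}.
\end{proof}

\subsection{Passing to the limit}

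The bounds \eqref{eq:unif} place $E_n$ in $L^3$, which is exactly the dual of $L^{3/2}$, and we have no compactness in that space. We make up for this with the equimeasurability of the functions $f_n(t)$.

\begin{prop}\label{prop:limit}
Along a subsequence, $f_n(t)$ converges weakly in $L^1(\RR^6)$ to some $f(t)$ for every $t\geq0$, and $E_n\to E=K\ast\rho$ in $L^1_\loc([0,\infty)\times\RR^3)$. The limit is a weak solution on $[0,\infty)$. It is weakly continuous in $L^1(\RR^6)$, has mass $\cM$, and satisfies \eqref{eq:casimir}, \eqref{eq:force} and \eqref{eq:density}.
\end{prop}

\begin{proof}
\emph{Step 1: Compactness of $f_n$.} For every $T>0$,
\[
\int_{\RR^6}\sup_{0\leq t\leq T}|Z_n(t,z)-z|\,\fin(z)\dd z\leq(1+T)\,\Pi_n.
\]
The family $\{f_n(t):n\geq1,\ t\leq T\}$ is therefore tight. It is equimeasurable, so it is relatively weakly compact in $L^1$ by the Dunford-Pettis theorem. For $\varphi\in\mathcal C_c^\infty(\RR^6)$ the equation gives
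\[
\Big|\frac{\mathrm d}{\mathrm dt}\int_{\RR^6}f_n\varphi\dd z\Big|\leq C_\varphi\big(\cM+\|\rho_n(t)\|_{L^{3/2}}^2\big),
\]
and the right-hand side is bounded in $L^{3/2}(0,T)$. The Arzel\`a-Ascoli theorem and a diagonal extraction provide a subsequence such that $f_n(t)\rightharpoonup f(t)$ in $L^1$ for all $t\geq0$, with $f$ weakly continuous. Then $f(t)$ has mass $\cM$, and $\rho_n(t)\rightharpoonup\rho(t)$ in $L^1(\RR^3)$. Since $\|f_n(t)\|_{L^{3/2}}=\cN$, we also have $f_n\rightharpoonup f$ in $L^{3/2}((0,T)\times\RR^6)$.

\smallskip
\noindent\emph{Step 2: Estimates on the limit.} Weak lower semicontinuity gives \eqref{eq:casimir}, and also $\iint|v|f(t)\leq\liminf\Pi_n$ for $t\leq T$. Together with Fatou's lemma it gives the bound on $\rho$ in \eqref{eq:density}, and the bound on $E$ follows from \eqref{eq:HLS}. Then
\[
\int_0^T\!\!\int_{\RR^3}|E|\rho\dd x\dd t\leq C\int_0^T\|\rho\|_{L^{3/2}}^2\dd t\leq C(\cN^4T)^{1/3}(\cP+\cN^4T)^{2/3},
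\]
which completes the proof of \eqref{eq:force}.

\smallskip
\noindent\emph{Step 3: Convergence of the fields.} Given $\eps>0$, write $K=K'+K''$, where $K'$ is continuous with compact support and $\|K''\|_{L^1+L^\infty}\leq\eps$. Since $K'\ast\eta_n\to K'$ uniformly, the functions $K'\ast\eta_n\ast\rho_n$ are uniformly bounded and converge to $K'\ast\rho$ at every point $(t,x)$. The contributions of $K''$ to $E_n(t)$ and to $E(t)$ have norm at most $\eps\cM$ in $L^1+L^\infty$. Hence $E_n\to E$ in $L^1_\loc([0,\infty)\times\RR^3)$.

\smallskip
\noindent\emph{Step 4: The nonlinear term.} Let $\varphi$ be a test function supported in $[0,T]\times B\times B$, where $B$ is a ball. We write
\[
E_nf_n-Ef=E\,(f_n-f)+(E_n-E)\,f_n.
\]
Tested against $\nabla_v\varphi$, the first term tends to zero because $E\cdot\nabla_v\varphi\in L^3((0,T)\times\RR^6)$. In the second term we separate the sets $\{f_n\leq\Lambda\}$ and $\{f_n>\Lambda\}$. By equimeasurability, its contribution is at most
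\[
C_\varphi\,\Lambda\,\|E_n-E\|_{L^1((0,T)\times B)}+C_\varphi\,\|E_n-E\|_{L^3((0,T)\times\RR^3)}\,\big\|\fin\one_{\{\fin>\Lambda\}}\big\|_{L^{3/2}}.
\]
This tends to zero when $n\to\infty$ and then $\Lambda\to\infty$. The other terms of \eqref{eq:weak} are linear, so $f$ is a weak solution.
\end{proof}

\subsection{Flow and energy in the Poisson case}

We recall a result of DiPerna and Lions \cite[Sections II and III]{DL89}. Let $b\in L^1(0,T;W^{1,1}_\loc(\RR^6))$ be a divergence free vector field such that
\begin{equation}\label{eq:growth}
\frac{|b|}{1+|z|}\in L^1(0,T;L^1(\RR^6))+L^1(0,T;L^\infty(\RR^6)).
\end{equation}
Then $b$ has a measure preserving flow $Z$, defined almost everywhere. Moreover, for $h^{\mathrm{in}}\in L^1\cap L^\infty$, the function $Z(t)_\#h^{\mathrm{in}}$ is the only distributional solution of $\partial_th+\operatorname{div}(bh)=0$ in $L^\infty(0,T;L^1\cap L^\infty)$ with datum $h^{\mathrm{in}}$.

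\begin{prop}\label{prop:flow}
In the Poisson case, the solution of Proposition~\ref{prop:limit} is Lagrangian.
\end{prop}

\begin{proof}
Let $b=(v,E(t,x))$. By \eqref{eq:density} and the Calder\'on-Zygmund inequality, $\nabla_xE\in L^3(0,T;L^{3/2})$. Where $|E|\leq1+|v|$ the ratio $|b|/(1+|z|)$ is bounded, and
\[
\iint_{\{1+|v|<|E(t,x)|\}}\frac{|E(t,x)|}{1+|v|}\dd x\dd v\leq C\|E(t)\|_{L^3}^3.
\]
Thus \eqref{eq:growth} follows from \eqref{eq:density}, and $b$ has a flow $Z$.

Let $h^{\mathrm{in}}=\min(\fin,\Lambda)$. The functions $h_n=Z_n(t)_\#h^{\mathrm{in}}$ are bounded in $L^\infty(0,T;L^1\cap L^\infty)$. Since $E_n\to E$ in $L^1_\loc$, any of their weak-$*$ limit points solves the transport equation with field $b$, and so equals $Z(t)_\#h^{\mathrm{in}}$. From $h_n\leq f_n$ we get $Z(t)_\#h^{\mathrm{in}}\leq f(t)$ for almost every $t$. Letting $\Lambda\to\infty$ and comparing the masses, we find $Z(t)_\#\fin=f(t)$. Both sides are continuous in time as distributions, so the equality holds for all $t$.
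\end{proof}

The following interpolation inequality is classical. It will also be used in Section~\ref{sec:steady}.

\begin{lem}\label{lem:interp}
Let $g\geq0$ on $\RR^6$ and $\rho_g=\int g\dd v$. Then
\[
\|\rho_g\|_{L^{5/4}}\leq C\|g\|_{L^{7/5}}^{7/10}\,\cT(g)^{3/10},\qquad
\|\rho_g\|_{L^{6/5}}\leq C\|g\|_{L^1}^{1/6}\|g\|_{L^{7/5}}^{7/12}\,\cT(g)^{1/4}.
\]
\end{lem}

\begin{proof}
For all $R>0$, $\rho_g(x)\leq CR^{6/7}\|g(x,\cdot)\|_{L^{7/5}}+R^{-2}\int|v|^2g\dd v$. Optimizing in $R$ and using H\"older's inequality in $x$ gives the first bound. The second one follows by interpolation with $L^1$.
\end{proof}

\begin{prop}[Energy inequality]\label{prop:energy}
In the Poisson case, if $\cT(\fin)<\infty$, the solution of Proposition~\ref{prop:limit} satisfies \eqref{eq:energy} for all $t\geq0$.
\end{prop}

\begin{proof}
We have $K_n=-\gamma\nabla(|x|^{-1}\ast\eta_n)$, and this potential is smooth, bounded and even. Hence
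\[
\cT(f_n(t))+\frac\gamma2\cD(\rho_n(t),\eta_n\ast\rho_n(t))
\]
does not depend on $t$. By \eqref{eq:HLS2} and Lemma~\ref{lem:interp}, the second term is bounded in absolute value by $\cT(f_n(t))^{1/2}$ times a constant depending on $\fin$. It follows that $\cT(f_n(t))$ and $\|\rho_n(t)\|_{L^{5/4}}$ are bounded uniformly in $n$ and $t$.

Fix $t\geq0$ and $\eps>0$. Write $|x|^{-1}=W'+W''$, where $W'$ is continuous with compact support and $\|W''\|_{L^{5/2}+L^\infty}\leq\eps$. By Young's inequality, the contributions of $W''$ to $\cD(\rho_n,\eta_n\ast\rho_n)$ and to $\cD(\rho,\rho)$ are $O(\eps)$, uniformly in $n$. The contribution of $W'$ passes to the limit, because $W'\ast\eta_n\to W'$ uniformly and $\rho_n(t)\otimes\rho_n(t)$ converges narrowly to $\rho(t)\otimes\rho(t)$. So the potential energies converge, at time $t$ and at time $0$. We conclude by the lower semicontinuity of $\cT$.
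\end{proof}

\subsection{Proof of Theorem~\ref{theo:exist}}\label{sec:proof1}

The solution and its estimates are given by Proposition~\ref{prop:limit}. The two statements specific to the Poisson case are Proposition~\ref{prop:flow} and Proposition~\ref{prop:energy}.\qed

\subsection{Estimates for arbitrary Lagrangian solutions}\label{sec:lag}

The proof of Proposition~\ref{prop:unif} used that $\Pi_n$ is finite. For a general Lagrangian solution we first prove finiteness where $\fin$ is bounded. We then remove this restriction with an envelope argument of the kind used for dispersive equations, the level sets playing the part of the frequencies.

\begin{prop}\label{prop:lag}
Under the assumptions of Theorem~\ref{theo:lag}, $\Pi(\cO)\leq C(\cP+\cN^4T)$.
\end{prop}

\begin{proof}
Since $\dot V=E(t,X)$, every Borel set $\Omega\subset\cO$ satisfies
\begin{equation}\label{eq:PiOmega}
\Pi(\Omega)\leq\cP+\int_0^T\!\!\int_{\RR^3}|E|\rho_\Omega\dd x\dd t.
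\end{equation}
For $J\in\ZZ$ let $\cO_J=\{0<\fin\leq2^J\}$ and $\pi_J=\Pi(\cO_J)$. We abbreviate $L^2((0,T)\times\RR^3)$ to $L^2_{t,x}$.

\smallskip
\noindent\emph{Step 1: A rough bound.} Let $\Omega=\cO_J\cap\{\ell\leq R\}$, so that $\Pi(\Omega)<\infty$. By \eqref{eq:PiOmega} and \eqref{eq:keyL2},
\[
\Pi(\Omega)\leq\cP+C\,2^{J/4}\cN^{1/4}\|E\|_{L^2_{t,x}}\Pi(\Omega)^{1/2}.
\]
Solving for $\Pi(\Omega)$ and letting $R\to\infty$, we get
\[
\pi_J\leq2\cP+C\,2^{J/2}\cN^{1/2}\|E\|_{L^2_{t,x}}^2.
\]
Consequently the numbers
\[
S_J=\sup_{k\geq J}2^{J-k}\pi_k
\]
are finite. By definition, $\pi_k\leq S_k\leq2^{k-J}S_J$ for $k\geq J$.

\smallskip
\noindent\emph{Step 2: Interaction between the levels.} By \eqref{eq:K},
\[
|E|\leq|x|^{-2}\ast\rho_{\cO_J}+\sum_{k>J}|x|^{-2}\ast\rho_{\Omega_k}.
\]
We insert this in \eqref{eq:PiOmega} with $\Omega=\cO_J$. By \eqref{eq:HLS} and \eqref{eq:key}, the first term contributes at most $C(\cN^4T)^{1/3}\pi_J^{2/3}$. For $k>J$, interpolation and \eqref{eq:masses} give
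\[
\|\rho_{\Omega_k}(t)\|_{L^{6/5}}\leq m(\Omega_k)^{2/3}\|\rho_{\Omega_k}(t)\|_{L^2}^{1/3}\leq C\,2^{-k/3}\,\cN\,\|\rho_{\Omega_k}(t)\|_{L^2}^{1/3}.
\]
We now use the second inequality of \eqref{eq:HLS}, H\"older's inequality in time with exponents $3$, $2$, $6$, and \eqref{eq:keyL2}. The term of index $k$ contributes at most
\[
C\,2^{-k/3}\,\cN\,T^{1/3}\,\|\rho_{\cO_J}\|_{L^2_{t,x}}\|\rho_{\Omega_k}\|_{L^2_{t,x}}^{1/3}
\leq C(\cN^4T)^{1/3}\,2^{-(k-J)/4}\,\pi_J^{1/2}\pi_k^{1/6}.
\]
The right-hand side is bounded by $C(\cN^4T)^{1/3}2^{-(k-J)/12}S_J^{2/3}$. Summing over $k>J$, we obtain
\begin{equation}\label{eq:boot}
\pi_J\leq\cP+C(\cN^4T)^{1/3}S_J^{2/3}\quad\text{for all }J\in\ZZ.
\end{equation}

\smallskip
\noindent\emph{Step 3: Conclusion.} Write \eqref{eq:boot} for an index $k\geq J$, multiply by $2^{J-k}$ and use $S_k\leq2^{k-J}S_J$. Taking the supremum over $k$ gives
\[
S_J\leq\cP+C(\cN^4T)^{1/3}S_J^{2/3}.
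\]
Since $S_J$ is finite, $\pi_J\leq S_J\leq C(\cP+\cN^4T)$. We let $J\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:lag}}

Each of the two terms on the left of \eqref{eq:force} is at most $\Pi(\cO)$, so \eqref{eq:force} follows from Proposition~\ref{prop:lag}. Then \eqref{eq:density} follows from \eqref{eq:key} and \eqref{eq:HLS}. For a test function $\varphi$ and almost every $z\in\cO$,
\[
\varphi(0,z)+\int_0^T(\partial_t\varphi+v\cdot\nabla_x\varphi+E\cdot\nabla_v\varphi)(t,Z(t,z))\dd t=0.
\]
We integrate against $\fin(z)\dd z$. Since $Ef$ is integrable, Fubini's theorem applies and gives \eqref{eq:weak}.\qed

\section{Singular steady states and non-existence}\label{sec:steady}

This section concerns the gravitational case, so that $\cE(f)=\cT(f)-\frac12\cD(\rho_f,\rho_f)$ with $\rho_f=\int f\dd v$. We minimize the energy over the convex set
\[
\cB=\Big\{f\geq0\ :\ \cT(f)<\infty\ \text{ and }\ \int_Af\dd z\leq\min\big(1,|A|^{1/3}\big)\ \text{for all Borel }A\subset\RR^6\Big\}.
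\]
Steady states of stellar dynamics are classically obtained by constrained minimization, see Guo and Rein \cite{GR} and \cite{Rein}. Rearrangements with respect to the microscopic energy, which appear in Lemma~\ref{lem:EL}, were used by Lemou, M\'ehats and Rapha\"el \cite{LMR}. The constraint above is chosen so as to force a singularity.

\subsection{Minimizers of the energy}

Let $f\in\cB$. Choosing $A=\{f>s\}$ shows that $|\{f>s\}|\leq\min(s^{-1},s^{-3/2})$. Since also $\|f\|_{L^1}\leq1$, the set $\cB$ is bounded in $L^{3/2,\infty}$ and in $L^p$ for each $1\leq p<3/2$. Lemma~\ref{lem:interp} and \eqref{eq:HLS2} then give
\begin{equation}\label{eq:onB}
\|\rho_f\|_{L^{5/4}}\leq C\cT(f)^{3/10},\qquad\|\rho_f\|_{L^{6/5}}\leq C\cT(f)^{1/4},\qquad\cE(f)\geq\cT(f)-C\cT(f)^{1/2}.
\end{equation}
We denote by $g^*$ the symmetric decreasing rearrangement of a function $g$ on $\RR^3$, and we set $f^\sharp(\cdot,v)=f(\cdot,v)^*$ for each $v$. The function $f^\sharp$ is equimeasurable with $f$ and has the same kinetic energy, so $f^\sharp\in\cB$.

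\begin{prop}\label{prop:min}
The energy attains its minimum on $\cB$, and this minimum is negative.
\end{prop}

\begin{proof}
If $g$ is the indicator function of the unit cube of $\RR^6$, then $g(\eps x,v/\eps)$ belongs to $\cB$. Its energy is $\eps^2\cT(g)-\frac\eps2\cD(\rho_g,\rho_g)$, which is negative for small $\eps$. By \eqref{eq:onB} the infimum is finite, and a minimizing sequence $(g_n)$ has bounded kinetic energy.

We have
\[
\cD(\rho_{g_n},\rho_{g_n})=\iint_{\RR^6}\cD\big(g_n(\cdot,v),g_n(\cdot,v')\big)\dd v\dd v'.
\]
By the Riesz rearrangement inequality \cite[Theorem 3.7]{LL} we may thus replace $g_n$ by $g_n^\sharp$. The densities $\rho_{g_n}$ are then radial, non-increasing and bounded in $L^1\cap L^{5/4}$. They are therefore dominated by a fixed multiple of $\min(|x|^{-3},|x|^{-12/5})$, which belongs to $L^{6/5}(\RR^3)$. By Helly's theorem and dominated convergence, a subsequence converges strongly in $L^{6/5}$.

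We may also assume that $g_n\rightharpoonup f$ in $L^{7/5}(\RR^6)$. The constraints pass to the limit for bounded sets $A$, hence for all $A$, and $\cT(f)\leq\liminf\cT(g_n)$. So $f\in\cB$. The bound on $\cT(g_n)$ prevents any loss of mass at large velocities, so the limit of $\rho_{g_n}$ is $\rho_f$. By \eqref{eq:HLS2} the potential energies converge, and $f$ is a minimizer.
\end{proof}

From now on $f$ is an arbitrary minimizer and $\rho=\rho_f$. Note that $f\neq0$. We introduce
\[
\psi=|x|^{-1}\ast\rho\in L^6(\RR^3),\qquad e(x,v)=\frac{|v|^2}2-\psi(x),
\]
and, for $s<0$,
\begin{equation}\label{eq:a}
a(s)=|\{e<s\}|=\frac{8\sqrt2\,\pi}3\int_{\RR^3}(\psi+s)_+^{3/2}\dd x.
\end{equation}
The function $a$ is finite, continuous and non-decreasing, and it tends to $0$ at $-\infty$. It tends to $+\infty$ as $s\to0^-$, because $\psi$ is bounded below by a positive multiple of $(1+|x|)^{-1}$. We set $a(s)=+\infty$ for $s\geq0$. For $\tau>0$, let $s_\tau$ be the smallest solution of $a(s)=\tau$. Then
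\begin{equation}\label{eq:Atau}
A_\tau:=\{a(e)<\tau\}=\{e<s_\tau\},\qquad|A_\tau|=\tau.
\end{equation}
In particular $a(e)>0$ almost everywhere.

\begin{lem}[Form of the minimizers]\label{lem:EL}
Almost everywhere,
\begin{equation}\label{eq:EL}
f=\frac13\,a(e)^{-2/3}\,\one_{\{a(e)<1\}}.
\end{equation}
Moreover $\rho$ is a translate of $\rho^*$.
\end{lem}

\begin{proof}
Call $h$ the right-hand side of \eqref{eq:EL}. By \eqref{eq:Atau}, $h$ is equimeasurable with the function $\tau\mapsto\frac13\tau^{-2/3}$ on $(0,1)$. It therefore satisfies the constraints on sets in the definition of $\cB$, and
\[
\int_{\{e<s\}}h\dd z=\min\big(1,a(s)^{1/3}\big)\quad\text{for all }s<0.
\]
Let $h_R=h\one_{\{|v|\leq R\}}$, which belongs to $\cB$. Since $e<0$ wherever $h>0$, \eqref{eq:onB} gives
\[
\cT(h_R)\leq\int_{\RR^3}\psi\rho_{h_R}\dd x\leq C\|\psi\|_{L^6}\cT(h_R)^{1/4}.
\]
Letting $R\to\infty$ we find that $\cT(h)<\infty$, so $h\in\cB$.

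By convexity of $\cB$, the derivative of $\eps\mapsto\cE(f+\eps(h-f))$ at $\eps=0$ is non-negative. This means that $\int ef\leq\int eh$. The layer cake formula and the constraints on $f$ then give
\[
\int_{\RR^6}ef\dd z\leq\int_{\RR^6}eh\dd z=-\int_{-\infty}^0\min\big(1,a(s)^{1/3}\big)\dd s\leq-\int_{-\infty}^0\int_{\{e<s\}}f\dd z\dd s\leq\int_{\RR^6}ef\dd z.
\]
All these inequalities are equalities. Hence $\int_{\{e<s\}}f=\min(1,a(s)^{1/3})$ for almost every $s<0$, and by continuity for all $s<0$. In particular $\int_{A_\tau}f=\tau^{1/3}$ for $0<\tau\leq1$.

Let $A$ be a set of finite measure disjoint from $A_\tau$. The constraint for $A\cup A_\tau$ yields
\[
\int_Af\dd z\leq(\tau+|A|)^{1/3}-\tau^{1/3}\leq\frac13\tau^{-2/3}|A|.
\]
So $f\leq\frac13\tau^{-2/3}$ almost everywhere on $\{a(e)\geq\tau\}$. Letting $\tau$ run over the rationals of $(0,1)$, we get $f\leq h$ almost everywhere on $A_1$. Both functions have integral one on $A_1$ and $\|f\|_{L^1}\leq1$, so $f=h$.

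By \eqref{eq:EL}, $f(x,v)=\Phi(\psi(x),v)$ with $\Phi$ non-decreasing in its first argument. Therefore $f^\sharp(x,v)=\Phi(\psi^*(x),v)$ almost everywhere. The function $\int\Phi(\cdot,v)\dd v$ is also non-decreasing, so the density of $f^\sharp$ is $\rho^*$. Minimality gives $\cD(\rho^*,\rho^*)\leq\cD(\rho,\rho)$. Since $|x|^{-1}$ is strictly decreasing, the case of equality in the Riesz inequality \cite[Theorem 3.9]{LL} shows that $\rho$ is a translate of $\rho^*$.
\end{proof}

\subsection{The central cusp}

We now show that a minimizer concentrates at least as much mass near its center as a density of the form $c|x|^{-2}$, which is the profile of the singular isothermal sphere.

\begin{prop}[Non-integrability of the force]\label{prop:cusp}
Let $f$ be a minimizer of $\cE$ on $\cB$ and let $E=\nabla\psi$ be its field. Then $Ef\notin L^1_\loc(\RR^6)$.
\end{prop}

\begin{proof}
After a translation, $\rho$ is radial and non-increasing. We write $\psi=\psi(r)$ with $r=|x|$, and $\mu(r)=\int_{\{|y|<r\}}\rho\dd y$. By Newton's theorem, $|E|=-\psi'(r)=\mu(r)/r^2$. Since $\rho$ is non-increasing and non-zero, $\mu$ is positive and
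\begin{equation}\label{eq:doubling}
\mu(Lr)\leq L^3\mu(r)\quad\text{for all }L\geq1\text{ and }r>0.
\end{equation}

\smallskip
\noindent\emph{Step 1: Volume of the sublevel sets of $e$.} Let $\sigma(r)=a(-\psi(r))$. By \eqref{eq:a}, $\sigma(r)^{2/3}$ is a constant multiple of the norm of $\psi-\psi(r)$ in $L^{3/2}(\{|x|<r\})$. We claim that
\begin{equation}\label{eq:sigma}
c\,r\mu(r)\leq\sigma(r)^{2/3}\leq C\,r\mu(r).
\end{equation}
For $|x|\leq r/2$, \eqref{eq:doubling} gives
\[
\psi(x)-\psi(r)\geq\int_{r/2}^r\frac{\mu(r')}{r'^2}\dd r'\geq\frac{\mu(r/2)}r\geq\frac{\mu(r)}{8r},
\]
and the lower bound follows. The mass lying outside the ball of radius $r$ creates a constant potential inside this ball. So for $|x|<r$,
\[
\psi(x)-\psi(r)\leq\int_{\{|y|<r\}}\frac{\rho(y)}{|x-y|}\dd y.
\]
The norm of $|x|^{-1}$ in $L^{3/2}(\{|x|<2r\})$ is $Cr$, and Minkowski's inequality gives the upper bound.

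\smallskip
\noindent\emph{Step 2: Mass near the center.} Choose $r_0>0$ with $\mu(r_0)<1$, and let $r\leq r_0$. The set $\{e<-\psi(r)\}$ is contained in $\{|x|<r\}$, and by Lemma~\ref{lem:EL} it carries the mass $\min(1,\sigma(r)^{1/3})$. Hence
\[
\sigma(r)^{1/3}\leq\mu(r)<1.
\]
With the lower bound in \eqref{eq:sigma} we get $c\,r\mu(r)\leq\mu(r)^2$. There is thus $\kappa>0$ such that
\begin{equation}\label{eq:cusp}
\mu(r)\geq\kappa r\quad\text{for }0<r\leq r_0.
\end{equation}

\smallskip
\noindent\emph{Step 3: The force on slow particles.} Let $L=\exp(1/\kappa)$ and $r\leq r_0/L$. By \eqref{eq:cusp}, $\psi(r)-\psi(Lr)\geq\kappa\log L=1$. If $|x|=r$ and $|v|\leq1$, we therefore have $e(x,v)<-\psi(Lr)$, and so $a(e)\leq\sigma(Lr)<1$. By \eqref{eq:EL}, \eqref{eq:sigma} and \eqref{eq:doubling}, at almost every such point
\[
f(x,v)\geq\frac13\sigma(Lr)^{-2/3}\geq\frac c{Lr\,\mu(Lr)}\geq\frac c{L^4\,r\,\mu(r)}.
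\]
Multiplying by $|E|=\mu(r)/r^2$, we obtain
\[
|E(x)|\,f(x,v)\geq c\,L^{-4}\,|x|^{-3}\quad\text{for almost all }|x|\leq r_0/L,\ |v|\leq1.
\]
The right-hand side is not integrable on this set.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:sharp}}\label{sec:proof3}

Let $\fin$ be a minimizer given by Proposition~\ref{prop:min}, translated so that its density is radial and non-increasing. Being in $\cB$, it has the announced integrability, and its kinetic and potential energies are finite.

To prove (i), suppose that $f$ is a weak solution on $[0,T)$, and let $t$ be a time at which \eqref{eq:casimir} and \eqref{eq:energy} hold. Taking $s=0$ in \eqref{eq:casimir} gives $\|f(t)\|_{L^1}\leq1$. Let $A$ be a set of measure $\tau\in(0,1]$, and let $s=\frac13\tau^{-2/3}$. By \eqref{eq:EL} and \eqref{eq:Atau}, $\int(\fin-s)_+=\tau^{1/3}-s\tau$. Hence
\[
\int_Af(t)\dd z\leq s\tau+\int_{\RR^6}(f(t)-s)_+\dd z\leq\tau^{1/3}.
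\]
Together with \eqref{eq:energy}, this shows that $f(t)$ belongs to $\cB$ and is a minimizer. By Proposition~\ref{prop:cusp}, $E(t)f(t)\notin L^1_\loc(\RR^6)$. On the other hand, $Ef\in L^1_\loc([0,T)\times\RR^6)$ by the definition of a weak solution, so $E(t)f(t)\in L^1_\loc(\RR^6)$ for almost every $t$. The times at which \eqref{eq:casimir} and \eqref{eq:energy} both hold thus form a null set.

To prove (ii), observe that the density of $\fin$ is bounded outside every neighborhood of the origin. Its field $E=-\mu(|x|)x/|x|^3$ is therefore locally Lipschitz on $\RR^3\setminus\{0\}$, and it belongs to $L^2(\RR^3)$ by \eqref{eq:HLS}. Along a characteristic, $e$ and $x\wedge v$ are conserved. Since $\psi\leq1/|x|$,
\[
\frac{|x\wedge v|^2}{2|x|^2}\leq\frac{|v|^2}2\leq e+\frac1{|x|}.
\]
A characteristic with $x\wedge v\neq0$ thus stays away from the origin, has bounded velocity, and exists for all times. These characteristics form a measure preserving flow, defined almost everywhere. By \eqref{eq:EL}, $\fin$ is a function of $e$, so it is invariant under this flow. Hence $f(t)=\fin$ is a Lagrangian solution. By Proposition~\ref{prop:cusp} it is not a weak solution.\qed

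\end{document}
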